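\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,esint,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{\widetilde v}

\title[Parameter Recovery from $G^{2/3}$ Observations]{Parameter Recovery for the 2D Navier--Stokes Equations Via Continuous Data Assimilation with $G^{2/3}$ Observations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Parameter recovery, continuous data assimilation, Navier--Stokes equations, determining modes, compressed sensing}

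\begin{document}

\begin{abstract}
We consider continuous data assimilation for the periodic 2D Navier--Stokes equations with unknown viscosity. Carlson, Hudson, and Larios showed that the assimilation error is controlled by the viscosity error when the number of observations is of order $G\log G$, where $G$ is the Grashof number. Using a nonlinear interpolant, we obtain the same conclusion from $O(G^{2/3})$ linear observations, or from $O(G^{2/3}(\log G)^{1/3+\eps})$ Fourier modes. For a nonzero steady force of fixed smooth shape, we prove that the same observations recover the viscosity and the solution exponentially fast, from any initial guess and with no non-degeneracy assumption on the solution. We also show that the order $G^{2/3}$ is optimal for determining the solution. No set of $cG^{2/3}$ Fourier modes is determining for all forces, and any $m\le cG^{2/3}$ linear observations amplify model errors by a factor exponential in $G^{2/3}/m$.
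\end{abstract}

\maketitle

\section{Introduction}

A simulation of a fluid needs an initial state and a viscosity, and in practice neither is known exactly. Measurements of the flow can make up for both. Since measurements are expensive, one would like to know how many are required. We study this question for the two-dimensional Navier--Stokes equations on the torus, in terms of the Grashof number $G$.

In the algorithm of Azouani, Olson, and Titi (AOT) \cite{AOT}, an unknown solution of $du/dt=\mathcal F(u)$ is approximated by a solution of
\[
\frac{dv}{dt}=\mathcal F(v)-\mu I_h(v-u),
\]
where $I_h$ is a linear interpolant built from about $h^{-2}$ observations. Carlson, Hudson, and Larios \cite{CHL} ran this algorithm with a viscosity $\nu_2$ different from the true viscosity $\nu_1$. Their main result is the bound
\begin{equation}\label{CHLbound}
\limsup_{t\to\infty}\|v(t)-u(t)\|_{H^1}\le K\,\frac{|\nu_2-\nu_1|}{\sqrt{\nu_2}},
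\end{equation}
valid when $h^{-2}\gtrsim G\log G$. They also proposed a rule for updating $\nu_2$ during the simulation. They observed numerically that it recovers $\nu_1$ and $u$ exponentially fast, and left the proof open.

Even when the viscosity is known, the best general bound we are aware of for the number of determining modes \cite{FP}, nodes, or volume elements is the bound $O(G)$ of Jones and Titi \cite{JT}. The global attractor is much smaller. Its dimension is $O(G^{2/3}(\log G)^{1/3})$ by Constantin, Foias, and Temam \cite{CFT}, and can be of order $G^{2/3}$ by Liu \cite{Liu}. We close the gap between these two exponents. We prove \eqref{CHLbound} with $O(G^{2/3})$ linear observations, with no logarithm. If only Fourier modes may be observed, then $O(G^{2/3}(\log G)^{1/3+\eps})$ of them suffice: the modes in a disc, together with a sparse set of higher ones. The observations depend on $G$ but not otherwise on the force or the solution. We then give an update rule that recovers the viscosity from the same data, and we prove lower bounds of order $G^{2/3}$.

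We modify the AOT algorithm in two ways. The interpolant is nonlinear, and it also corrects the advecting velocity. The reason is as follows. The estimates that lead to $O(G)$ must allow for a flow whose vorticity gradient is concentrated in a region of size $G^{-1/2}$. A uniform grid has to resolve that scale everywhere. However, the error such a flow generates is also concentrated, and a concentrated function can be reconstructed from few measurements by $L^1$ minimization. To use this, we estimate the vorticity error in a norm equivalent to $L^1$ instead of $L^2$.

Reconstruction by $L^1$ minimization comes from compressed sensing \cite{CRT,Do}, and our use of it follows \cite{CDD,KT}. The observations are supplied by theorems of Kashin, Garnaev, and Gluskin \cite{Ka,GG} and of Gu\'edon, Mendelson, Pajor, and Tomczak-Jaegermann \cite{GMPT}. Bounded test functions of the kind we use are standard for equations with $L^1$ data \cite{BG}. Inserting observations into the nonlinear term goes back at least to \cite{OT}, and a different nonlinear feedback is studied in \cite{CLT}. Our lower bounds rest on the analysis of Kolmogorov flows in \cite{MS,Liu}.

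The recovery of the viscosity has been studied by several authors since \cite{CHL}. Martinez \cite{Ma} proved convergence of the update rule of \cite{CHL} under a non-degeneracy condition at the update times. Biswas and Hudson \cite{BH} gave a priori conditions for identifiability on the attractor, and a convergent algorithm. Martinez, Strikwerda, and Wan \cite{MSW} recently obtained error bounds under an excitation condition. These works observe all modes $|k|\le N$. In \cite{BH,MSW}, $N$ must exceed the size of the flow divided by the viscosity, which amounts to order $G^2$ modes in the worst case. The steady problem is treated in \cite{RRW}. Our update rule differs from that of \cite{CHL}. Like the method of \cite{PWM}, it fits the parameter to the observed part of the equation. It does so by least absolute deviations, which tolerates a small set of large errors (compare \cite{CT}). Finally, we note that for a \emph{fixed} generic autonomous equation a single functional is determining \cite{KKZ}. That result does not give observations that work for all forces, or a bound such as \eqref{CHLbound}.

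Section~\ref{secPre} sets up the equations and constructs the observations and the interpolant. Section~\ref{secError} bounds the error caused by a wrong viscosity. Section~\ref{secRec} presents the recovery algorithm and proves its convergence. Section~\ref{secOpt} contains the lower bounds.

\section{Preliminaries}\label{secPre}

We work on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ with normalized measure, and write $\|\cdot\|_p$ for the $L^p$ norm. Let $H$ and $V$ be the spaces of mean-zero, divergence-free fields in $L^2$ and $H^1$, with norms $|u|=\|u\|_2$ and $\|u\|=\|\nabla u\|_2$. Let $A=-\Delta$, let $B(u,v)$ be the projection of $u\cdot\nabla v$ onto $H$, and let $P_N$ be the projection onto the modes $|k|\le N$. The Navier--Stokes equations are
\begin{equation}\label{NSE}
\frac{du}{dt}+\nu_1Au+B(u,u)=f,\qquad u(0)\in V,
\end{equation}
where $f(t)\in H$ and $|f(t)|\le F$ for some $F>0$. There is a unique global strong solution \cite{CF}. Its vorticity $\omega=\curl u$ satisfies $\|\omega\|_2=\|u\|$ and $\|\nabla\omega\|_2=|Au|$. The enstrophy balance
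\begin{equation}\label{enstrophy}
\tfrac12\tfrac{d}{dt}\|u\|^2+\nu_1|Au|^2=(f,Au)
\end{equation}
gives a time $t_0$ such that, for $t\ge s\ge t_0$,
\begin{equation}\label{apriori}
\|u(t)\|^2\le\frac{2F^2}{\nu_1^2},\qquad
\int_s^t|Au|^2\,d\tau\le\frac{F^2}{\nu_1^2}\Big(t-s+\frac2{\nu_1}\Big).
\end{equation}
Throughout, $\eps\in(0,1/4]$ is fixed, and $c,C,c_0,c_1,c_2$ denote positive constants that depend only on $\eps$.

\subsection{The Observations}

Fix a smooth radial function $\chi$ that equals $1$ on the unit disc and $0$ outside the disc of radius $2$. For $j\ge0$, let $\Delta_j$ be the Fourier multiplier $\chi(2^{-j}k)-\chi(2^{1-j}k)$, so that $\sum_j\Delta_j$ is the identity on mean-zero functions. Let $X_j$ be the space of real trigonometric polynomials with spectrum in
$\mathcal A_j=\{k\in\mathbb Z^2:2^{j-1}<|k|<2^{j+1}\}$. Since $4^j\le\#\mathcal A_j\le16\cdot4^j$,
\begin{equation}\label{Nik}
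\|h\|_2\le4\cdot2^j\|h\|_1\qquad\text{for }h\in X_j.
\end{equation}

\begin{definition}\label{defObs}
Let $N\ge16$ be an integer and let $\Lambda\ge1$. An \emph{observation system of type $(N,\Lambda)$} is a sequence of subspaces $Z_j\subset X_j$ such that $Z_j=\{0\}$ when $2^j\le2N$, $Z_j=X_j$ for all large $j$, and
\begin{equation}\label{width}
\|h\|_2\le\beta_j\|h\|_1\quad\text{for }h\in Z_j,\qquad\text{where }\beta_j=\Lambda(2^j/N)^{3/2}.
\end{equation}
Let $\Pi_j$ be the orthogonal projection of $X_j$ onto the complement of $Z_j$. The \emph{observations} of $u$ are the functions $\Pi_j\Delta_j\curl u$.
\end{definition}

The observations consist of $m=\sum_j\operatorname{codim}Z_j$ real linear functionals, and they determine $P_Nu$. To construct them we quote two results.

\begin{theorem}\label{thmCited}
Let $1<k<n$ be integers.
\begin{enumerate}
\item[(i)] \cite{Ka,GG} There is a subspace of $\mathbb R^n$ of codimension at most $k$ on which
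$\|a\|_{\ell^2}\le Ck^{-1/2}\sqrt{\log(en/k)}\,\|a\|_{\ell^1}$.
\item[(ii)] \cite[Theorem 3]{GMPT} Let $\mathcal A\subset\mathbb Z^2$ have $n$ elements, and suppose $M=\sqrt{(n/k)\log k}\ge e$. There is $S\subset\mathcal A$ with $\#S\le k$ such that $\|h\|_2\le CM(\log M)^{5/2}\|h\|_1$ for all $h$ with spectrum in $\mathcal A\setminus S$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lemSystems}
For each $N\ge16$ there are observation systems of type $(N,\Lambda)$ as follows.
\begin{enumerate}
\item[(a)] $\Lambda=C$, with $m\le CN^2$.
\item[(b)] $\Lambda=C\sqrt{\log N}(\log\log N)^{5/2}$, using at most $CN^2$ Fourier modes of $u$.
\item[(c)] $\Lambda=4N$, using only the modes $|k|<4N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x_j=2^j/N$. The blocks with $x_j\le2$ involve only the modes $|k|<4N$. By \eqref{Nik}, the choice $Z_j=X_j$ satisfies \eqref{width} with the constant $4Nx_j$. This proves (c). Since $4Nx_j\le4x_j^{3/2}$ when $x_j\ge N^2$, we make the same choice for these $j$ in (a) and (b). For $2<x_j<N^2$, let $k_j=\lfloor N^2x_j^{-1/2}\rfloor$. Then
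\[
N\le k_j<N^2,\qquad 4^j/k_j\le2x_j^{5/2},\qquad\textstyle\sum_jk_j\le CN^2.
\]

For (a), let $a$ be the vector of values of $h\in X_j$ on the uniform grid with $n=16\cdot4^j$ points. Then $\|h\|_2=n^{-1/2}\|a\|_{\ell^2}$, and $n^{-1}\|a\|_{\ell^1}\le C\|h\|_1$ by the Marcinkiewicz--Zygmund inequality. Let $Z_j$ consist of those $h$ for which $a$ lies in the subspace of Theorem~\ref{thmCited}(i), with $k=k_j$. Then \eqref{width} holds with the constant $Cx_j^{5/4}\sqrt{\log(ex_j)}\le Cx_j^{3/2}$.

For (b), apply Theorem~\ref{thmCited}(ii) to $\mathcal A_j$ with $k=k_j$, obtaining a set $S_j$. Let $Z_j$ consist of the $h\in X_j$ whose coefficients vanish on $\pm S_j$. Here $e\le M\le Cx_j^{5/4}\sqrt{\log N}$, so $M(\log M)^{5/2}\le Cx_j^{3/2}\sqrt{\log N}(\log\log N)^{5/2}$.
\end{proof}

\subsection{The Interpolant and the Assimilated Equations}

For $y$ in the range of $\Pi_j$, let $R_j(y)$ be the minimizer of
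\begin{equation}\label{decoder}
z\mapsto\int_{\mathbb T^2}\big(z^2+16^{-j}\|y\|_2^2\big)^{1/2}\,dx\qquad\text{over }z\in y+Z_j.
\end{equation}
Clearly $R_j(0)=0$. For $y\ne0$ the functional is smooth and coercive, with positive definite Hessian. Hence the minimizer is unique, and it is $C^1$ in $y\neq0$ by the implicit function theorem. Being homogeneous of degree one, $R_j$ is globally Lipschitz. We define $\cI(w)\in V$ by the finite sum
\[
\curl\cI(w)=\sum_jR_j(\Pi_j\Delta_j\curl w).
\]
Thus $\cI(w)$ depends only on the observations of $w$, is Lipschitz with respect to $\|\curl w\|_1$, and lies in a fixed finite-dimensional space of smooth fields.

Given an approximate viscosity $\nu_2>0$ and $\mu>0$, the assimilated equations for $v$ and its vorticity $\xi=\curl v$ are
\begin{equation}\label{DA}
\partial_t\xi+\tv\cdot\nabla\xi-\nu_2\Delta\xi=\curl g-\mu\curl\cI(v-u),\qquad \tv=v-\cI(v-u).
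\end{equation}
The model force $g\in L^2_{\rm loc}(H)$ equals $f$, except in Lemma~\ref{lemKey} and Section~\ref{secOpt}. These equations involve $u$ only through its observations.

\begin{lemma}
For $v(0)\in V$, \eqref{DA} has a unique solution with $v\in C([0,T];V)\cap L^2(0,T;\mathcal D(A))$ and $\partial_t\xi\in L^2(0,T;H^{-1})$ for all $T>0$.
\end{lemma}

\begin{proof}
Since $\tv$ is divergence free, the Galerkin approximations satisfy
\[
\tfrac{d}{dt}\|\xi\|_2^2+\nu_2\|\nabla\xi\|_2^2\le|g|^2/\nu_2+L(\|\xi\|_2^2+\|\omega\|_2^2),
\]
where $L$ depends on $\mu$ and $\cI$. Existence follows from the Aubin--Lions lemma and the continuity of $\cI$. For two solutions with difference $\xi'$, the advecting velocities differ by at most $L\|\xi'\|_2$ in $L^4$. Hence $\frac{d}{dt}\|\xi'\|_2^2\le L'(1+\|\xi\|_4^2)\|\xi'\|_2^2$ for some $L'$, and Gr\"onwall's inequality gives uniqueness.
\end{proof}

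\subsection{The Interpolation Error}

Let $\Psi$ be the even function with $\Psi(0)=\Psi'(0)=0$ and $\Psi''(s)=(1+|s|)^{-1-\eps}$. Since $\Psi$ is convex and $\Psi'$ is concave on $[0,\infty)$,
\begin{equation}\label{Psi}
|\Psi'|\le1/\eps,\qquad\Psi(s)\le s\Psi'(s)\le2\Psi(s),\qquad c(|s|-1)\le\Psi(s)\le|s|/\eps.
\end{equation}
For nonzero $\theta\in H^1$, define $\lambda=\lambda(\theta)>0$ and $D=D(\theta)\ge0$ by
\[
\int\Psi(\theta/\lambda)\,dx=1,\qquad D^2=\int\Psi''(\theta/\lambda)|\nabla\theta|^2\,dx,
\]
and put $\lambda(0)=D(0)=0$. Then $\lambda$ is the Luxemburg norm of $\Psi$, and $c\|\theta\|_1\le\lambda(\theta)\le C\|\theta\|_1$. The quantity $D$ is the corresponding dissipation. It is weaker than $\|\nabla\theta\|_1$, but the next lemma shows that it serves the same purpose outside a small set.

\begin{lemma}\label{lemOsc}
Let $\theta\in H^1$, $j\ge0$, and $b\ge1$. There is a set $E\subset\mathbb T^2$ of measure at most $1/b$ such that
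\[
\int_{E^c}|\Delta_j\theta|\,dx\le Cb^{\eps/2}2^{-j}D(\theta).
\]
Moreover, $\|\Delta_j\theta\|_1\le C2^{(\eps-1)j}D(\theta)$.
\end{lemma}

\begin{proof}
By homogeneity we may assume $\lambda(\theta)=1$, so that $\|\theta\|_1\le C$. Regard $\theta$ as a periodic function on $\mathbb R^2$. For a disc $Q$ of radius $\ell$, let $\theta_Q$ be the mean of $\theta$ over $Q$, and put
\[
M_Q=\fint_Q(1+|\theta|),\quad d_Q^2=\ell^2\fint_Q\Psi''(\theta)|\nabla\theta|^2,\quad Y=\ell\fint_Q|\nabla\theta|,\quad o_Q=\fint_Q|\theta-\theta_Q|.
\]
The Sobolev--Poincar\'e inequality gives $(\fint_Q|\theta-\theta_Q|^2)^{1/2}\le CY$. By the Cauchy--Schwarz and H\"older inequalities,
\[
Y\le d_Q\Big(\fint_Q(1+|\theta|)^{1+\eps}\Big)^{1/2}
\le d_QM_Q^{\frac{1-\eps}2}\Big(\fint_Q(1+|\theta|)^2\Big)^{\eps/2}
\le Cd_QM_Q^{\frac{1-\eps}2}(M_Q+Y)^\eps.
\]
If $Y\le M_Q$, we combine this with $o_Q\le CY$. If $Y>M_Q$, it gives $M_Q^{1-\eps}\le Y^{1-\eps}\le Cd_QM_Q^{(1-\eps)/2}$, which we combine with $o_Q\le2M_Q$. In both cases,
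\begin{equation}\label{osc}
o_Q\le Cd_QM_Q^{(1+\eps)/2}.
\end{equation}

Let $Q_l(x)$ be the disc of radius $2^{l-j}$ centered at $x$, for $l\ge0$. The operator $\Delta_j$ is convolution on $\mathbb R^2$ with a Schwartz function of mean zero, rescaled to length $2^{-j}$. Subtracting $\theta_{Q_0}$ and using $\fint_{Q_l}|\theta-\theta_{Q_0}|\le C\sum_{i\le l}o_{Q_i}$, we find $|\Delta_j\theta(x)|\le C\sum_l2^{-4l}o_{Q_l(x)}$. By \eqref{osc},
\[
|\Delta_j\theta|\le CM^{(1+\eps)/2}d,\qquad M(x)=\sum_l2^{-l}M_{Q_l(x)},\qquad d(x)=\sum_l4^{-l}d_{Q_l(x)}.
\]
Fubini's theorem gives $\|M\|_1\le C$ and $\|d\|_2\le\sum_l4^{-l}2^{l-j}D=2^{1-j}D$. For any set $U$, it follows that
\[
\int_U|\Delta_j\theta|\,dx\le C\big(\sup_UM\big)^{\eps/2}2^{-j}D.
\]
The first claim follows with $E=\{M>b\|M\|_1\}$. The second follows from $\|M\|_\infty\le C4^j$.
\end{proof}

\begin{lemma}\label{lemInterp}
There is $c_0\ge1$ with the following property. For an observation system of type $(N,\Lambda)$, put
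\begin{equation}\label{etas}
\eta_1=c_0\Lambda^{1+\eps}N^{-2},\qquad\eta_2=c_0\Lambda^\eps N^{-1}.
\end{equation}
If $w\in\mathcal D(A)$, $\theta=\curl w$, and $e=w-\cI(w)$, then
\[
P_Ne=0,\qquad|e|\le\eps\eta_1D(\theta),\qquad\|\curl e\|_1\le\eps\eta_2D(\theta).
\]
\end{lemma}

\begin{proof}
Let $\theta_j=\Delta_j\theta$, $z_j=R_j(\Pi_j\theta_j)$, and $h_j=\theta_j-z_j\in Z_j$. Then $\curl e=\sum_{2^j>2N}h_j$, so $P_Ne=0$. Fix $j$ with $2^j>2N$. Since $\theta_j$ is admissible in \eqref{decoder}, inequality \eqref{Nik} and Lemma~\ref{lemOsc} give
\[
\|z_j\|_1\le\|\theta_j\|_1+4^{-j}\|\theta_j\|_2\le\|\theta_j\|_1+C2^{-j}D.
\]
Take $E$ from Lemma~\ref{lemOsc} with $b=16\beta_j^2$. By \eqref{width}, $\int_E|h_j|\le\|h_j\|_2/(4\beta_j)\le\frac14\|h_j\|_1$. Therefore
\[
\|z_j\|_1\ge\int_E(|\theta_j|-|h_j|)+\int_{E^c}(|h_j|-|\theta_j|)\ge\|\theta_j\|_1-2\int_{E^c}|\theta_j|+\tfrac12\|h_j\|_1.
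\]
Comparing the two displays yields $\|h_j\|_1\le C\beta_j^\eps2^{-j}D$, and hence $\|h_j\|_2\le C\beta_j^{1+\eps}2^{-j}D$. With $x_j=2^j/N>2$, we obtain
\[
\|\curl e\|_1\le\frac{C\Lambda^\eps D}{N}\sum_jx_j^{\frac32\eps-1},\qquad
|e|\le\sum_j2^{1-j}\|h_j\|_2\le\frac{C\Lambda^{1+\eps}D}{N^2}\sum_jx_j^{\frac32(1+\eps)-2}.
\]
Both exponents are at most $-1/8$, so both sums are bounded.
\end{proof}

\section{Error Due to the Viscosity}\label{secError}

We can now state the first result. Let $\nu_*>0$ be any lower bound for $\nu_2$; one may take $\nu_*=\nu_2$. We write $K$ for constants that depend only on $\eps$, $F$, $\nu_*$, the observation system, and a lower bound for $\nu_1$.

\begin{theorem}\label{thmError}
Let $u$ and $v$ solve \eqref{NSE} and \eqref{DA}, with $g=f$ and $\nu_2\ge\nu_*$. Put $G=F/(\nu_1\nu_*)$, and suppose that
\begin{equation}\label{res}
N^3\ge128c_0^2\Lambda^{1+2\eps}G,\qquad\mu=\frac{\nu_*}{8\eta_2^2}.
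\end{equation}
Then, for $t\ge s\ge t_0$,
\begin{equation}\label{mainbound}
\|v(t)-u(t)\|\le Ke^{-\mu(t-s)/4}\|v(s)-u(s)\|+K\frac{|\nu_2-\nu_1|}{\sqrt{\nu_2}}.
\end{equation}
Moreover, there is a set of times $\mathcal E$ of upper density at most $1/128$ such that
\begin{equation}\label{meanbound}
\limsup_{t\to\infty}\frac1t\int_{[t_0,t]\setminus\mathcal E}|\tv-u|^2\,d\tau\le C\eta_1^2F^2\Big(\frac1{\nu_1}-\frac1{\nu_2}\Big)^2.
\end{equation}
\end{theorem}

\begin{corollary}\label{corCount}
Let $G\ge3$. The conclusions of Theorem~\ref{thmError} hold for a suitable choice of $CG^{2/3}$ linear functionals, and for a suitable choice of $CG^{2/3}(\log G)^{1/3+\eps}$ Fourier modes. In particular, two solutions of \eqref{NSE} with the same force, viscosity, and observations approach each other exponentially fast.
\end{corollary}

\begin{proof}
In Lemma~\ref{lemSystems}(a), condition \eqref{res} holds with $N\le CG^{1/3}$. In (b) we have $\Lambda^{1+2\eps}\le C(\log N)^{(1+3\eps)/2}$, so it holds with $N^3\le CG(\log G)^{(1+3\eps)/2}$. If a solution $v$ of \eqref{NSE} has the same observations as $u$, then $\cI(v-u)=0$, so $v$ solves \eqref{DA} with $\nu_2=\nu_1$.
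\end{proof}

As in \cite{CHL}, the constant $K$ is exponentially large, because \eqref{apriori} allows long bursts of $|Au|$. Estimate \eqref{meanbound} shows that this loss does not occur at most times. The proof of the theorem rests on two lemmas. Set
\[
w=v-u,\qquad\theta=\curl w,\qquad e=w-\cI(w)=\tv-u,\qquad r=g-f-(\nu_2-\nu_1)Au.
\]
Subtracting the curl of \eqref{NSE} from \eqref{DA} gives
\begin{equation}\label{diff}
\partial_t\theta+\tv\cdot\nabla\theta-\nu_2\Delta\theta+\mu\theta=-e\cdot\nabla\omega+\mu\curl e+\curl r.
\end{equation}
Only the interpolation error $e$, and not $w$, multiplies $\nabla\omega$ here. This is the purpose of advecting by $\tv$.

\begin{lemma}\label{lemKey}
Assume \eqref{res} and $\nu_2\ge\nu_*$, and let $g$ be arbitrary. Then $\lambda=\lambda(\theta(t))$ and $D=D(\theta(t))$ satisfy, in the sense of distributions,
\begin{equation}\label{key}
\frac{d}{dt}\lambda^2+\frac{\nu_2}4D^2+(\mu-\gamma)\lambda^2\le\frac{|r|^2}{\nu_2},
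\qquad\text{where }\ \gamma(t)=\frac{\mu\nu_1^2}{256F^2}|Au(t)|^2.
\end{equation}
\end{lemma}

\begin{proof}
The function $\lambda$ is continuous in time. On the open set where $\lambda>0$, put $\vartheta=\theta/\lambda$ and $\kappa=\int\vartheta\Psi'(\vartheta)$. By \eqref{Psi}, $1\le\kappa\le2$. Differentiating $\int\Psi(\theta/\lambda)=1$ gives
\[
\kappa\,\frac{d\lambda}{dt}=\langle\partial_t\theta,\Psi'(\vartheta)\rangle.
\]
To justify this, mollify $\theta$ in time and apply the implicit function theorem. The mollifications converge locally in $C(L^2)\cap L^2(H^1)$, and their time derivatives converge in $L^2(H^{-1})$. Since $\Psi''$ is bounded and continuous, we can pass to the limit in the integrated identity.

Now insert \eqref{diff} and multiply by $\lambda$. The transport term vanishes. Since $\Psi''\le1$, integration by parts gives $\lambda\langle\curl r,\Psi'(\vartheta)\rangle\le|r|D$. Since $|\Psi'|\le1/\eps$, Lemma~\ref{lemInterp} gives
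\[
\int\Psi'(\vartheta)\,(-e\cdot\nabla\omega+\mu\curl e)\le(\eta_1|Au|+\mu\eta_2)D.
\]
Hence
\[
\kappa\Big(\frac12\frac{d}{dt}\lambda^2+\mu\lambda^2\Big)+\frac{\nu_2}2D^2\le(\eta_1|Au|+\mu\eta_2)\lambda D+\frac{|r|^2}{2\nu_2}.
\]
Multiplying by $2/\kappa\in[1,2]$ and using Young's inequality, we obtain
\[
\frac{d}{dt}\lambda^2+2\mu\lambda^2+\frac{\nu_2}4D^2\le\frac8{\nu_*}\big(\eta_1^2|Au|^2+\mu^2\eta_2^2\big)\lambda^2+\frac{|r|^2}{\nu_2}.
\]
By \eqref{res}, $8\mu^2\eta_2^2/\nu_*=\mu$ and $8\eta_1\eta_2G\le1/16$. The latter gives $8\eta_1^2|Au|^2/\nu_*\le\gamma$. This proves \eqref{key} where $\lambda>0$. Since $D=0$ where $\lambda=0$, adding the integrated inequality over the components of $\{\lambda>0\}$ gives it on every interval.
\end{proof}

\begin{lemma}\label{lemGood}
Under the hypotheses of Theorem~\ref{thmError}, let $J_i=[s+i/\mu,s+(i+1)/\mu]$ for $0\le i<n$, and let $\cX=\int_s^{s+n/\mu}|Au|^2$. There is a set $\cB$ of indices with
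\[
\frac{\#\cB}{\mu}\le\frac{\nu_1^2\cX}{128F^2}
\]
such that, for every $i_0\ge0$,
\[
\sum_{i\ge i_0,\ i\notin\cB}\int_{J_i}|e|^2\le C\eta_1^2\Big(\frac{(\nu_2-\nu_1)^2}{\nu_2^2}\cX+\frac{e^{-i_0/2}}{\nu_2}\|w(s)\|^2\Big).
\]
\end{lemma}

\begin{proof}
Put $i$ in $\cB$ if $\int_{J_l\cup\dots\cup J_i}\gamma>\frac12(i-l+1)$ for some $0\le l\le i$. Choose such a block for the largest index in $\cB$, then for the largest index in $\cB$ to the left of that block, and so on. The chosen blocks are disjoint and cover $\cB$. Hence $\#\cB\le2\int_s^{s+n/\mu}\gamma$, which is the first claim.

Let $\varphi(t)=\int_s^t(\mu-\gamma)$. By \eqref{key},
\[
\frac{\nu_2}4\int_{J_i}e^\varphi D^2\le\lambda(s)^2+\frac1{\nu_2}\sum_{l\le i}\int_{J_l}e^\varphi|r|^2.
\]
If $i\notin\cB$, $\tau\in J_i$, and $\tau'\in J_l$ with $l\le i$, then $\varphi(\tau')-\varphi(\tau)\le\frac32-\frac12(i-l)$. Thus, for $i\notin\cB$,
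\[
\nu_2\int_{J_i}D^2\le Ce^{-i/2}\lambda(s)^2+\frac{C(\nu_2-\nu_1)^2}{\nu_2}\sum_{l\le i}e^{-(i-l)/2}\int_{J_l}|Au|^2.
\]
Now sum over $i$, and use $|e|\le\eta_1D$ and $\lambda(s)\le C\|w(s)\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmError}]
For $t\ge s\ge t_0$, \eqref{apriori} gives
\[
\int_s^t\gamma\le\frac\mu{256}\Big(t-s+\frac2{\nu_1}\Big),\qquad\int_s^te^{-\mu(t-\tau)/2}|Au|^2\,d\tau\le K.
\]
Applying Gr\"onwall's inequality to \eqref{key}, we find
\begin{equation}\label{L1bound}
\lambda(t)^2\le Ke^{-\mu(t-s)/2}\lambda(s)^2+K(\nu_2-\nu_1)^2/\nu_2.
\end{equation}
To pass to the norm of $V$, we test \eqref{diff} with $\theta$:
\[
\frac12\frac{d}{dt}\|\theta\|_2^2+\nu_2\|\nabla\theta\|_2^2\le\big(\|e\|_\infty\|\omega\|_2+\mu|\cI(w)|+|r|\big)\|\nabla\theta\|_2.
\]
Here $\|\omega\|_2\le K$, $\|\cI(w)\|_\infty\le K\lambda$, and $\|w\|_\infty\le C\|\theta\|_3$. For every $\delta>0$ we also have $\|\theta\|_3\le\delta\|\nabla\theta\|_2+C_\delta\|\theta\|_1$. Hence the expression in parentheses is at most $\frac14\nu_*\|\nabla\theta\|_2+K\lambda+|r|$, and similarly $\mu\|\theta\|_2^2\le\nu_*\|\nabla\theta\|_2^2+K\lambda^2$. Therefore
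\[
\frac{d}{dt}\|\theta\|_2^2+\mu\|\theta\|_2^2\le K\lambda^2+\frac{4(\nu_2-\nu_1)^2}{\nu_2}|Au|^2.
\]
Together with \eqref{L1bound} and $\|\theta\|_2=\|w\|$, this gives \eqref{mainbound}.

For \eqref{meanbound}, apply Lemma~\ref{lemGood} with $s=t_0$ and $i_0=0$. Whether $i\in\cB$ does not depend on $n$. Let $\mathcal E=\bigcup_{i\in\cB}J_i$, let $n\to\infty$, and use \eqref{apriori}.
\end{proof}

\section{Parameter Recovery}\label{secRec}

In this section $f\in H$ is nonzero and independent of time, and $F=|f|$. We assume only that $\nu_1$ lies in a known interval $[\nu_*,\nu^*]$, and we put $G_*=F/\nu_*^2$.

\subsection{A Posteriori Error Estimate}

Let $\phi=P_{N/2}f$. For a time interval $J_i=[\tau_i,\tau_{i+1}]$, define
\begin{equation}\label{ab}
a_i=\int_{J_i}(u,A\phi)\,dt,\qquad
b_i=\int_{J_i}\big(|\phi|^2-(B(\tv,\tv),\phi)\big)\,dt-\big(u(\tau_{i+1})-u(\tau_i),\phi\big).
\end{equation}
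Both numbers can be computed from $v$ and the observations. Testing \eqref{NSE} with $\phi$ and using $\tv=u+e$ shows that
\[
\rho_i:=b_i-\nu_1a_i=\int_{J_i}\int_{\mathbb T^2}\nabla\phi:(e\otimes u+u\otimes e+e\otimes e)\,dx\,dt.
\]
Since $P_Ne=0$, we may replace $u$ on the right by $u-P_{N/2}u$, whose norm is at most $4N^{-2}|Au|\le4\eta_1|Au|$. Therefore
\begin{equation}\label{rho}
|\rho_i|\le C\|\nabla\phi\|_\infty\int_{J_i}\big(\eta_1|Au||e|+|e|^2\big)\,dt.
\end{equation}

\subsection{The Algorithm}

By Lemma~\ref{lemGood}, $\rho_i$ is small for most $i$, but it may be very large for the others. For this reason we estimate $\nu_1$ by a weighted median of the ratios $b_i/a_i$, rather than by a time average.

\begin{algorithm}[ht]
\caption{}\label{alg}
\begin{algorithmic}[0]
\State \textbf{input} $\alpha_0\in[\nu_*,\nu^*]$, $v(0)\in V$, and $T=n/\mu$ with $n$ an integer
\For{$k=0,1,2,\dots$}
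\State continue the solution of \eqref{DA} over $[kT,(k+1)T]$ with $\nu_2=\alpha_k$
\State compute \eqref{ab} on the $n$ consecutive subintervals $J_i$ of length $1/\mu$
\State $\alpha_{k+1}\gets$ the least minimizer of $\sum_i|b_i-\alpha a_i|$ over $\alpha\in[\nu_*,\nu^*]$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thmRec}
There is $c_1>0$ such that the following holds. Suppose that \eqref{res} holds with $G_*$ in place of $G$, and that
\begin{equation}\label{force}
|f-\phi|\le\frac{c_1F}{\sqrt{1+G_*}},\qquad\eta_1^2\|\nabla\phi\|_\infty\le c_1\nu_*^2.
\end{equation}
Then there is $T_*$, depending only on $\eps$, $F$, $\nu_*$, $\nu^*$, and the observation system, with the following property. For every $T\ge T_*$, every $\nu_1,\alpha_0\in[\nu_*,\nu^*]$, and all $u(0),v(0)\in V$, Algorithm~\ref{alg} satisfies
\[
|\alpha_k-\nu_1|+\sup_{kT\le t\le(k+1)T}\|v(t)-u(t)\|=O(2^{-k})\qquad\text{as }k\to\infty.
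\]
\end{theorem}

Condition \eqref{force} involves only known quantities, and says that the observations resolve the force. The idea of the proof is that the enstrophy balance makes $\sum_ia_i$ large for every solution, so that no non-degeneracy needs to be assumed.

\begin{proof}
Consider a window $[s,s+T]$ with $s=kT\ge t_0$. Write $\delta_k=|\alpha_k-\nu_1|$, $W_k=\|w(kT)\|$, and $\cX=\int_s^{s+T}|Au|^2$.

\emph{Step 1: a lower bound for $\cX$.} Integrate \eqref{NSE} over the window, and use \eqref{apriori} and $|B(u,u)|\le C|Au|^2$. This gives
\[
TF\le2\sqrt2F/\nu_1+\nu_1\sqrt{T\cX}+C\cX.
\]
If $T\ge6/\nu_*$, one of the last two terms is at least $TF/4$. In either case,
\begin{equation}\label{Xlower}
\nu_1^2\cX\ge\frac{c_2F^2T}{1+G_*}.
\end{equation}

\emph{Step 2: the weights.} By \eqref{enstrophy} and \eqref{apriori},
\[
\sum_ia_i=\int_s^{s+T}(Au,\phi)\,dt\ge\nu_1\cX-\frac{F^2}{\nu_1^2}-|f-\phi|\sqrt{T\cX}.
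\]
Take $c_1\le\sqrt{c_2}/8$ and $T\ge8(1+G_*)/(c_2\nu_*)$. By \eqref{force} and \eqref{Xlower}, each subtracted term is then at most $\nu_1\cX/8$. Next let $i_0=\lfloor c_2n/(128(1+G_*))\rfloor$, and let $\cG=\{i_0\le i<n\}\setminus\cB$, with $\cB$ as in Lemma~\ref{lemGood}. By that lemma and \eqref{Xlower}, the intervals $J_i$ with $i\notin\cG$ have total length at most $\nu_1^2\cX/(64F^2)$. Since $|\phi|\le F$, the Cauchy--Schwarz inequality gives $\sum_{i\notin\cG}|a_i|\le\nu_1\cX/8$. Hence
\begin{equation}\label{weights}
\sum_{i\in\cG}|a_i|-\sum_{i\notin\cG}|a_i|\ge\sum_ia_i-2\sum_{i\notin\cG}|a_i|\ge\frac{\nu_1\cX}2.
\end{equation}

\emph{Step 3: the update.} Since $\nu_1$ is admissible in the minimization,
\[
\sum_i|\rho_i-(\alpha_{k+1}-\nu_1)a_i|\le\sum_i|\rho_i|.
\]
The $i$th term on the left is at least $\delta_{k+1}|a_i|-|\rho_i|$, which we use for $i\in\cG$. It is also at least $|\rho_i|-\delta_{k+1}|a_i|$, which we use for $i\notin\cG$. With \eqref{weights}, this gives
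\[
\delta_{k+1}\le\frac4{\nu_1\cX}\sum_{i\in\cG}|\rho_i|.
\]
Put $p=\delta_k/\alpha_k$ and $q=e^{-i_0/4}W_k/\sqrt{\nu_*\cX}$. Lemma~\ref{lemGood} gives $\sum_{i\in\cG}\int_{J_i}|e|^2\le C\eta_1^2\cX(p+q)^2$. By \eqref{rho} and \eqref{force},
\[
\delta_{k+1}\le Cc_1\frac{\nu_*^2}{\nu_1}\,(p+p^2+q+q^2).
\]
Since $\delta_k\le\max(\alpha_k,\nu_1)$, we have $\nu_*^2(p+p^2)/\nu_1\le2\delta_k$. We now fix $c_1$ small enough that
\begin{equation}\label{rec1}
\delta_{k+1}\le\tfrac14\delta_k+\zeta(T)(W_k+W_k^2).
\end{equation}
By \eqref{Xlower} and the choice of $i_0$, we may take $\zeta(T)$ to depend only on $T$ and the quantities listed in the theorem, with $\zeta(T)\to0$ as $T\to\infty$.

\emph{Step 4: contraction.} Apply Theorem~\ref{thmError} on the window. It gives a constant $K$, independent of $T$ and $k$, such that
\begin{equation}\label{rec2}
\|w(t)\|\le Ke^{-\mu(t-kT)/4}W_k+K\delta_k\qquad\text{for }kT\le t\le(k+1)T.
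\end{equation}
Choose $T_*$ so large that, in addition, $Ke^{-\mu T/4}\le\frac14$ and $\zeta(T)(1+2K\nu^*)\le1/(16K)$ for $T\ge T_*$. Then $W_{k+1}\le\frac14W_k+K\delta_k$. Since $\delta_k\le\nu^*$, it follows that $W_k\le2K\nu^*$ for all large $k$. For such $k$, \eqref{rec1} gives
\[
\delta_{k+1}+\frac{W_{k+1}}{4K}\le\frac12\Big(\delta_k+\frac{W_k}{4K}\Big).
\]
Together with \eqref{rec2}, this proves the theorem.
\end{proof}

\begin{corollary}\label{corRec}
Let $f\in\mathcal D(A)$ be nonzero, with $|Af|\le\sigma|f|$, and let $G_*\ge3$. Algorithm~\ref{alg} recovers $\nu_1$ and $u$ exponentially fast from any of the following sets of observations:
\begin{enumerate}
\item[(a)] $CG_*^{2/3}+C_\sigma$ suitable linear functionals;
\item[(b)] $CG_*^{2/3}(\log G_*)^{1/3+\eps}+C_\sigma$ suitable Fourier modes;
\item[(c)] the lowest $C_\sigma G_*^{1+2\eps}$ Fourier modes.
\end{enumerate}
Here $C_\sigma$ depends only on $\sigma$ and $\eps$.
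\end{corollary}

\begin{proof}
We have $|f-\phi|\le4\sigma F/N^2$ and $\|\nabla\phi\|_\infty\le C\sigma F\sqrt{\log N}$. Condition \eqref{res} gives $G_*\le N^3$ and $\eta_1^2G_*\le\Lambda/N$. So \eqref{force} holds once $\sigma N^{-1/2}$ and $\sigma\Lambda N^{-1}\sqrt{\log N}$ are small. For the systems (a) and (b) of Lemma~\ref{lemSystems}, this happens as soon as $N\ge C_\sigma$. For system (c), both \eqref{res} and \eqref{force} follow from $N^{2-2\eps}\ge C_\sigma G_*\sqrt{\log N}$. This holds for $N^2=C_\sigma G_*^{1+2\eps}$, with a larger $C_\sigma$, because $(1+2\eps)(1-\eps)>1$.
\end{proof}

\begin{remark}
For an arbitrary nonzero $f\in H$ we have $\|\nabla\phi\|_\infty\le CN^2F$, so system (a) satisfies \eqref{res} and \eqref{force} for all large $N$. Some dependence on the shape of $f$ is unavoidable. If $f$ is a shear in one unobserved Fourier mode, then $u=A^{-1}f/\nu_1$ is a steady state whose observed modes vanish for every $\nu_1$.
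\end{remark}

\section{Optimality}\label{secOpt}

We now show that the order $G^{2/3}$ cannot be lowered, even when the viscosity $\nu$ is known. For Fourier modes, we show that the data fail to determine the solution. For general functionals, we show that they fail to determine it stably, in the following sense.

\begin{definition}
Let $\Phi:\mathcal D(A)\to\mathbb R^m$ be linear. Let $\mathcal C(\Phi,G)\in[0,\infty]$ be the least constant such that
\[
\|v-u\|_{L^2(-\infty,0;H)}\le\frac{\mathcal C(\Phi,G)}{\nu m}\,\|g-f\|_{L^2(-\infty,0;H)}
\]
whenever $u$ and $v$ are as follows. The field $u$ is a steady state with force $f$, where $|f|\le\nu^2G$. The field $v$ is a strong solution on $(-\infty,0]$ with force $g$. Finally, $\Phi v(t)=\Phi u$ for almost every $t$, and $\|v(t)-u\|\to0$ as $t\to-\infty$.
\end{definition}

\begin{theorem}\label{thmOpt}
There are absolute constants $c,C>0$ such that the following hold for all $G\ge C$.
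\begin{enumerate}
\item[(i)] For every $S\subset\mathbb Z^2$ with $\#S\le cG^{2/3}$, there is a smooth force with $|f|\le\nu^2G$ that has two distinct steady states whose Fourier coefficients agree on $S$.
\item[(ii)] Every $\Phi$ with $1\le m\le cG^{2/3}$ satisfies $\mathcal C(\Phi,G)\ge c\exp(cG^{2/3}/m)$.
\item[(iii)] Some $\Phi$ with $m\le CG^{2/3}$ satisfies $\mathcal C(\Phi,G)\le C$.
\end{enumerate}
\end{theorem}

The proof uses the Kolmogorov flow $u=(U\sin sx_2,0)$, which is a steady state with force $\nu Au$. Its linearization is $\mathcal Lw=-\nu Aw-B(u,w)-B(w,u)$. The next lemma is the continued fraction argument of \cite{MS,Liu}, with the explicit ranges that we need.

\begin{lemma}\label{lemKolm}
Let $s=12l$ with $l\ge1$ an integer. Let $a\in[\frac12,\frac23]$ and $b\in[0,\frac1{12}]$ be such that $sa$ and $sb$ are integers. In each of the following cases, the equation $\mathcal Lw=\nu s^2\varsigma w$ has a smooth real solution $w\ne0$ with spectrum in $\Sigma_{a,b}=\{\pm s(a,b+n):n\in\mathbb Z\}$:
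\begin{enumerate}
\item[(i)] $\varsigma=0$, for some $U\in(0,32\nu s]$;
\item[(ii)] $U=32\nu s$, for some $\varsigma\in(1,27)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\theta=\curl w$ the equation reads
\[
\nu s^2\varsigma\theta=\nu\Delta\theta-U\sin(sx_2)\,\partial_1(\theta+s^2\Delta^{-1}\theta).
\]
Insert $\theta=\sum_n\theta_ne^{is(ax_1+(b+n)x_2)}$, and put $p_n=a^2+(b+n)^2$ and $z_n=(1-1/p_n)\theta_n$. We obtain
\begin{equation}\label{recur}
d_nz_n=\tau(z_{n+1}-z_{n-1}),\qquad d_n=\frac{(\varsigma+p_n)p_n}{p_n-1},\qquad\tau=\frac{Ua}{2\nu s}.
\end{equation}
We have $\frac14\le p_0<\frac12$, $\frac54\le p_1<1.62$, and $p_n>1$ for $n\ne0$. So for $\varsigma\ge0$ we have $d_0<0$, $\varsigma/3\le|d_0|\le\varsigma+\frac12$, and $d_n\ge\varsigma+p_n$ for $n\ne0$.

For $n\ge1$, define the continued fractions $q_{\pm n}=(d_{\pm n}/\tau+q_{\pm(n+1)})^{-1}$. Since $d_n\to\infty$ as $|n|\to\infty$, they converge locally uniformly in $\tau>0$ and $\varsigma\ge0$, and $0<q_{\pm n}\le\tau/d_{\pm n}$. The sequence
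\[
z_0=1,\qquad z_n=(-1)^nq_1\cdots q_n,\qquad z_{-n}=q_{-1}\cdots q_{-n}
\]
decays faster than exponentially and solves \eqref{recur} for $n\ne0$. It solves \eqref{recur} for $n=0$ exactly when
\[
\Theta(\tau,\varsigma):=\tau(q_1+q_{-1})-|d_0|=0.
\]
If $\tau\ge8$ and $\varsigma\le1$, then $d_1\le14$ and $d_2\ge4$. Thus $\tau q_1\ge(d_1/\tau^2+1/d_2)^{-1}>2$, and $\Theta>0$. On the other hand, $\Theta(\tau,0)<0$ for small $\tau$. So $\Theta(\tau,0)=0$ for some $\tau\in(0,8)$, which gives (i). In case (ii) we have $8\le\tau\le32/3$, so $\Theta(\tau,27)\le2\tau^2/27-9<0$, and $\Theta$ vanishes for some $\varsigma\in(1,27)$. In both cases we take the real part of $\theta$, which is nonzero because $a>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmOpt}]
Let $l=\lfloor(G/23)^{1/3}/12\rfloor$ and $s=12l$. For $U\le32\nu s$, we have $|\nu Au|=\nu s^2U/\sqrt2<\nu^2G$. There are more than $2l^2$ admissible pairs $(a,b)$, and the sets $\Sigma_{a,b}$ are disjoint. Choose $c$ so that $cG^{2/3}\le2l^2$.

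(i) Some $\Sigma_{a,b}$ does not meet $S$. Take $u$ and $w$ from Lemma~\ref{lemKolm}(i). Since $\mathcal Lw=0$, both $u+\delta w$ and $u-\delta w$ are steady states for the force $f=\nu Au+\delta^2B(w,w)$. They agree on $S$, and $|f|\le\nu^2G$ for small $\delta>0$.

(ii) Take $U=32\nu s$ and $f=\nu Au$. Let $Y$ be the span of the eigenfunctions in Lemma~\ref{lemKolm}(ii), one for each pair $(a,b)$. They are orthogonal in $H$. Hence, with $\sigma=14\nu s^2$, the operator $M=\mathcal L-\sigma$ is symmetric on $Y$ and has norm at most $\frac{13}{14}\sigma$ there. Let $n=\lfloor2l^2/m\rfloor\ge1$. Since $\dim Y>nm$, there is $w_*\in Y$ with $|w_*|=1$ and $\Phi M^iw_*=0$ for $0\le i<n$. Define
\[
w(t)=e^{\sigma t}\sum_{i<n}\frac{t^i}{i!}M^iw_*,\qquad
h(t)=\frac{dw}{dt}-\mathcal Lw=-e^{\sigma t}\frac{t^{n-1}}{(n-1)!}M^nw_*.
\]
Then $\Phi w(t)=0$ for all $t$, and
\[
\int_{-\infty}^0|h|^2\,dt=\binom{2n-2}{n-1}\frac{|M^nw_*|^2}{(2\sigma)^{2n-1}}\le\frac\sigma2\Big(\frac{13}{14}\Big)^{2n}.
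\]
For $-1/(2\sigma)\le t\le0$ we have $|w(t)|\ge e^{-1/2}(2-e^{1/2})$, so $\int_{-\infty}^0|w|^2\,dt\ge c/\sigma$. The field $v=u+\delta w$ solves the Navier--Stokes equations with force $g=f+\delta h+\delta^2B(w,w)$. Letting $\delta\to0$, we conclude that
\[
\mathcal C(\Phi,G)\ge\frac{c\nu m}{\sigma}\Big(\frac{14}{13}\Big)^n\ge\frac{c}{n+1}\Big(\frac{14}{13}\Big)^n.
\]
Since $n\ge cG^{2/3}/m$, this proves (ii) after decreasing $c$.

(iii) Take $\eps=1/4$, $\nu_1=\nu_2=\nu_*=\nu$, and $F=\nu^2G$. Let $\Phi$ be the system of Lemma~\ref{lemSystems}(a), with the least $N$ that satisfies \eqref{res}. If $\Phi v=\Phi u$, then $\cI(v-u)=0$, so $v$ solves \eqref{DA} with $e=v-u$ and $r=g-f$. Since $u$ is steady, \eqref{enstrophy} gives $|Au|\le F/\nu$, and so $\gamma\le\mu$. Integrating \eqref{key} from $-\infty$ and using $|e|\le\eta_1D$, we obtain
\[
\int_{-\infty}^0|v-u|^2\,dt\le\frac{4\eta_1^2}{\nu^2}\int_{-\infty}^0|g-f|^2\,dt.
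\]
Finally, $\eta_1\le CN^{-2}\le C/m$.
\end{proof}

\section{Conclusion}

We have shown that $O(G^{2/3})$ linear observations suffice to assimilate a two-dimensional periodic flow, with an error proportional to the error in the viscosity. When the observations resolve a nonzero steady force, they also recover the viscosity exponentially fast. This count is optimal up to a constant factor for stable determination by arbitrary linear observations. For exact determination by Fourier modes, it is optimal up to a factor $(\log G)^{1/3+\eps}$.

Several questions remain. We have not removed the logarithm for Fourier modes, and we do not know whether fewer than $cG^{2/3}$ general functionals can be determining in an unstable way. The forces in our lower bounds oscillate at wavenumber $G^{1/3}$, so a force of fixed shape may need fewer observations. Finally, our results concern the modified equations \eqref{DA} and Algorithm~\ref{alg}. They do not lower the number of observations needed by the linear AOT algorithm, and they do not prove convergence of the original update rule of \cite{CHL}.

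\end{document}
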